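\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[KPP Fronts in Arbitrary Media]{Long Time Behavior of Fisher-KPP Fronts in Arbitrary Inhomogeneous Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Fisher-KPP equations in arbitrary one-dimensional media forget their initial data: any two non-trivial solutions which initially vanish on a right half-line converge to each other, uniformly on $\R^+$, after a constant shift in time. The diffusion may be non-local or classical, and transition fronts need not exist. We also show that the non-local equation has a unique critical entire solution. It is the limit of solutions started far to the left, it is the slowest entire solution, and it is a transition front whenever one exists. It attracts localized solutions in periodic media and, along a set of density one, in all stationary ergodic media. The proofs replace the zero number argument by a maximum principle in two space variables.
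\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns the long time behavior of solutions of the reaction-diffusion equation
\begin{equation}\label{1.1}
u_t=Hu+f(x,u)
\end{equation}
on the line, with an inhomogeneous reaction of Fisher-KPP type \cite{Fisher,KPP}. Here $H$ is either the {\it non-local diffusion operator} $Hu:=J*u-u$ or the {\it classical} one, $Hu:=u_{xx}$. In the first case we assume that
\begin{itemize}
\item[(J1)] $J\in C(\R)$ is even, $J\ge0$, and $J(0)>0$;
\item[(J2)] $J$ vanishes outside some interval $[-\de,\de]$ and $\int_\R J(y)dy=1$.
\end{itemize}
In the second case we set $\de:=1$. We write $f(x,u)=ug(x,u)$ and assume that $g\in C^1(\R\times[0,1])$ satisfies, with some $M,\gamma>0$,
\begin{itemize}
\item[(F1)] $g(x,1)=0$ and $|g_x|,|g_u|\le M$;
\item[(F2)] $g_u\le-\gamma$.
\end{itemize}
The model case is $f(x,u)=a(x)u(1-u)$, with $a,a'$ bounded and $\inf a>0$. Nothing else is required of the dependence on $x$.

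All solutions below take values in $[0,1]$ and have Borel initial data. A solution on $\R\times[0,\infty)$ is {\it localized} if $u(\cdot,0)$ vanishes on some half-line $(y,\infty)$, but not almost everywhere on $\R$. An {\it entire solution} is a continuous solution $0<V<1$ on $\R^2$. It is a {\it transition front} \cite{BH} if $V(-\infty,t)=1$ and $V(\infty,t)=0$ for all $t$, and
\[
\sup_{t\in\R}\diam\{x:\eps\le V(x,t)\le1-\eps\}<\infty\qquad\text{for each }\eps>0.
\]
The {\it arrival time} of a solution $u$ at $x$ is $T_u(x):=\inf\{t:u(x,t)\ge\frac12\}$.

Fronts are of interest mainly because they describe what localized solutions look like at large times. For classical diffusion and homogeneous $f$, these solutions converge to the slowest traveling front \cite{KPP,Uchi}, and the initial datum only affects the constant term in its position \cite{Bramson}. For periodic $f$ they converge to the slowest pulsating front \cite{DGM,Giletti,HNRR}. For non-local diffusion and homogeneous $f$, such results are much more recent \cite{Graham,Roq} (see \cite{Aidekon} for the related branching random walks). In general inhomogeneous media, the problem has been solved for classical diffusion and ignition reactions. There the transition front is unique, and solutions converge to its time shifts \cite{MNRR,ZlaGen}.

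For KPP reactions in general media, attention has centered on the existence of transition fronts. With $a(x):=f_u(x,0)$, Zlato\v s \cite{ZlaInhomog} constructed them for classical diffusion when $\sup\sigma(\partial_{xx}+a)<2\inf a$. Lim and Zlato\v s \cite{LZ} did so for non-local diffusion when $a$ is close to a constant. In homogeneous media these constructions only produce fronts faster than the one selected by localized data. Periodic media with non-local diffusion are treated in \cite{CDM}, and almost periodic ones with classical diffusion in \cite{NR,LXZZ}. On the other hand, there are media without any transition fronts \cite{NRRZ}, and the width of a localized solution can be unbounded \cite{CDS,HN,DHH}.

For classical diffusion, Nadin \cite{Nadin} found a substitute which always exists, the {\it critical traveling wave} (see also Shen \cite{Shen} for random media). It is the steepest entire solution, and its construction rests on the zero number principle \cite{Angenent}, which non-local equations do not satisfy in general. As for the Cauchy problem in random media, the spreading speed \cite{GF} is known for classical diffusion. Under mixing and further assumptions, so are the fluctuations of the front position \cite{DS} and the tightness of the maximum of the associated branching Brownian motion \cite{CDO}. We know of no theorem that describes localized solutions up to $o(1)$ in a general KPP medium, for either diffusion.

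We prove such a theorem here. Three obstacles have to be overcome. First, there may be no front to compare with, so we compare two solutions with each other and show that they become ordered as $t\to\infty$ (Proposition \ref{P.3.1}). Second, we cannot count zeros. We use instead a maximum principle for functions of two space variables $x<y$. It expresses the fact that two paths on the line must come close in order to exchange their order, an idea which goes back to Karlin and McGregor \cite{KM}. For non-local diffusion this loses a constant factor, which we recover by a variance estimate in Section \ref{S3} and by an amplification argument in Section \ref{S4}. Third, we need Harnack inequalities in both directions of time (Lemmas \ref{L.2.2} and \ref{L.2.3}), although the non-local equation does not regularize. Our main result is the following.

\begin{theorem}\label{T.1.1}
Assume (F), and (J) if $H$ is non-local. For any two localized solutions $u,v$ of \eqref{1.1} there is a unique $\tau\in\R$ such that
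\[
\lim_{t\to\infty}\ \sup_{x\ge0}|v(x,t)-u(x,t+\tau)|=0.
\]
\end{theorem}

Our second result identifies the analog of the slowest traveling front. Let us call an entire solution $U$ {\it critical} if there is $\theta\in(0,1)$ such that for each entire solution $V$ and each $(x,t)\in\R^2$,
\begin{equation}\label{1.2}
U(x,t)\le\theta V(x,t)\quad\Longrightarrow\quad U(y,t)\le V(y,t)\ \text{ for all }y\ge x.
\end{equation}

\begin{theorem}\label{T.1.2}
Assume (F), and (J) if $H$ is non-local.

(i) Equation \eqref{1.1} has a critical entire solution $U$, which is unique up to time shifts and strictly increasing in $t$. We normalize it by $U(0,0)=\frac12$.

(ii) Let $y_n\to-\infty$ and let $u_n$ be solutions with $u_n(\cdot,0)=0$ on $(y_n,\infty)$. If there is $A$ such that $\inf_n\int_{y_n-A}^{y_n}u_n(x,0)dx>0$, then for each $R>0$,
\[
\lim_{n\to\infty}\ \sup_{|x|\le R,\ t\ge0}|u_n(x,t)-U(x,t-T_{u_n}(0))|=0.
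\]

(iii) There is $C$ such that $T_V(y)-T_V(x)\le(T_U(y)-T_U(x))_++C$ for all $x<y$ and all entire solutions $V$.

(iv) If \eqref{1.1} has a transition front, then $U$ is one, and for each localized solution $u$ and $\eps>0$ we have
$\limsup_{t\to\infty}\diam\{x\ge0:\eps\le u(x,t)\le1-\eps\}<\infty$.
\end{theorem}

Together the two theorems give convergence to $U$ in stationary media.

\begin{corollary}\label{C.1.3}
(i) Let $f$ be random, satisfy (F) with deterministic $M,\gamma$, and have a law which is invariant and ergodic under the shift $x\mapsto x+1$. There is a deterministic $c_*\in(0,\infty)$ such that the following holds almost surely. We have $T_U(n)/n\to1/c_*$ as $n\to\infty$, and there is a sequence $\sigma_n=o(n)$ such that for each localized solution $u$ there is $\tau\in\R$ with
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\ \sup_{|x-n|\le R,\ t\ge0}|u(x,t)-U(x,t+\tau-\sigma_n)|=0\qquad\text{for all }R>0.
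\]

(ii) If $f$ is $1$-periodic in $x$, then $U$ is a transition front with $U(x+1,t+1/c_*)=U(x,t)$. There is $\sigma(t)=o(t)$ such that for each localized solution $u$ there is $\tau\in\R$ with
\[
\lim_{t\to\infty}\ \sup_{x\ge0}|u(x,t)-U(x,t+\tau-\sigma(t))|=0.
\]
\end{corollary}

{\it Remarks.} 1. Theorem \ref{T.1.1} appears to be new for both diffusions. It applies also when no transition front exists and the widths of $u,v$ are unbounded. If both initial data are compactly supported, then by reflection it also holds on $x\le0$, with another shift.
\smallskip

2. For classical diffusion, the critical wave of \cite{Nadin} satisfies \eqref{1.2} and so equals $U$. In that case Theorem \ref{T.1.2} is essentially due to Nadin, apart from the general data in (ii). For non-local diffusion the theorem appears to be new.
\smallskip

3. If $f(x,u)=a(x)u(1-u)$ and $J,a$ are as in \cite[Theorem 1.1(iii)]{LZ}, then $U$ is a transition front and localized solutions have bounded width. In Corollary \ref{C.1.3}, no entire solution moves to the right with an asymptotic speed below $c_*$, by Theorem \ref{T.1.2}(iii).
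\smallskip

4. Hypothesis (F2) is stronger than the bound $f(x,u)\le a(x)u$, and our proofs need it. They give no rate of convergence. We do not claim that $U$ attracts localized solutions in non-stationary media, and we do not know in which ergodic media the averaging in Corollary \ref{C.1.3}(i) can be dropped.
\smallskip

After collecting some estimates in Section \ref{S2}, we prove the above results in Sections \ref{S3}--\ref{S5}. The proofs of the two Harnack inequalities are left to Sections \ref{S6} and \ref{S7}.

\section{Preliminaries (Growth and Harnack-Type Estimates)}\label{S2}

Unless stated otherwise, constants $c,C>0$ depend only on $H,M,\gamma$. Note that $\gamma(1-u)\le g(x,u)\le M(1-u)$.

Let $P_t:=e^{tH}$. In the classical case this is the convolution with the heat kernel $p_t$. In the non-local case $P_t\phi=e^{-t}\phi+p_t*\phi$, with $p_t:=e^{-t}\sum_{n\ge1}t^nJ^{*n}/n!$. In both cases $p_t$ is continuous and positive, and
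\begin{equation}\label{2.1}
\lim_{|x|\to\infty}\ \sup_{|y-x|\le\de}\frac{p_s(x)}{p_t(y)}=0\qquad\text{when }0<s<t.
\end{equation}
To see this in the non-local case, take $r\in(s,t)$. Only the terms with $n\ge|x|/\de$ contribute at $x$, so $p_s(x)\le e^{r-s}(s/r)^{|x|/\de}p_r(x)$. Also $p_r\le rP_rJ$, and the translates of $J$ by at most $\de$ lie below a fixed multiple of $p_{t-r}$. Since $P_rp_{t-r}\le p_t$, the ratio $p_r(x)/p_t(y)$ is bounded for $|y-x|\le\de$.

The difference of two solutions $u,v$ of \eqref{1.1} solves the linear equation
\begin{equation}\label{2.2}
q_t=Hq+b(x,t)q,
\end{equation}
with $b:=\int_0^1f_u(x,su+(1-s)v)ds$. When $u\ne v$, this equals $g(x,u)+v\frac{g(x,u)-g(x,v)}{u-v}$. Hence
\begin{equation}\label{2.3}
|b|\le2M\qquad\text{and}\qquad b\le\min\{g(x,u)-\gamma v,\ g(x,v)-\gamma u\}.
\end{equation}
A bounded solution $q\ge0$ of \eqref{2.2} satisfies for $s<t$
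\begin{equation}\label{2.4}
e^{-2M(t-s)}P_{t-s}q(\cdot,s)\le q(\cdot,t)\le e^{\int_s^t(b(\cdot,r)-1)dr}q(\cdot,s)+e^{2M(t-s)}p_{t-s}*q(\cdot,s),
\end{equation}
with the first term on the right absent in the classical case. (In the non-local case, iterate Duhamel's formula.) If $u$ solves \eqref{1.1}, then $u(\cdot,t)\ge P_{t-s}u(\cdot,s)$, and $\theta u$ is a sub-solution for each $\theta\in[0,1]$. Comparison with an exponential gives
\begin{equation}\label{2.5}
u(x,t)\le e^{Ct-(x-y)}\qquad\text{if }u(\cdot,0)=0\text{ on }(y,\infty).
\end{equation}

We will use the standard comparison principle for bounded sub- and super-solutions on open sets $\Omega\subseteq\R$, and on open sets $\Omega\subseteq\R^2$ with $H_x+H_y$ in place of $H$. The ordering is to be checked on $\Omega$ at the initial time, and at all times on the {\it boundary layer}. This consists of the points outside $\Omega$ which can be reached from $\Omega$ by changing one coordinate by at most $\de$.

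For a solution $u>0$, let $\calM_u\rho:=u^{-1}(\partial_t-H-g(x,u))(u\rho)$. In the two cases this equals
\[
\rho_t-\int_\R J(x-y)\frac{u(y,t)}{u(x,t)}[\rho(y,t)-\rho(x,t)]dy\qquad\text{and}\qquad\rho_t-\rho_{xx}-\frac{2u_x}u\rho_x.
\]
Thus $\calM_u1=0$, and $\calM_u\Phi(\rho)\le\Phi'(\rho)\calM_u\rho$ for convex $\Phi$.

Our first lemma is a uniform version of the hair-trigger effect.

\begin{lemma}\label{L.2.1}
For each $\eps\in(0,1)$ and $R>0$ there are $c,L>0$ such that the following holds. If $u$ is a solution, $\bar u$ is the average of $u(\cdot,s)$ over $[x-\de,x+\de]$, and $|y-x|\le R$, then
\[
u(y,t)\ge c\bar u\ \text{ for }t\ge s+1,\qquad u(y,t)\ge\min\{\eps^{-1}\bar u,1-\eps\}\ \text{ for }t\ge s+L.
\]
\end{lemma}

\begin{proof}
Let $\psi(y):=\cos\frac{y-x}A$ for $|y-x|\le\frac\pi2A$, and $\psi:=0$ elsewhere. For large $A$ we have $H\psi\ge-\frac{\gamma\eps}4\psi$, and $\psi\ge1-\frac\eps2$ on $[x-R,x+R]$. Positivity of $p_1$ gives $u(\cdot,s+1)\ge2c\bar u\psi$ for some $c\in(0,\frac14)$ depending on $A$. If $m'=\gamma m(1-\frac\eps4-m)$ and $m(s+1)=2c\bar u$, then $m\psi$ is a sub-solution, so $u\ge m\psi$. The claims follow because $m$ is non-decreasing, and $m'\ge\frac{\gamma\eps}4m$ as long as $m\le1-\frac\eps2$.
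\end{proof}

We say that $x$ is a {\it regular point} of a solution $u$ in two situations: when $u$ is defined for $t\ge0$ and $u(\cdot,0)=0$ on $(x-\de,x+\de)$, and when $u$ is defined on $\R^2$ and $u\le V$ for some entire solution $V$. So all points are regular for an entire solution. The next two lemmas are proved in Sections \ref{S6} and \ref{S7}.

\begin{lemma}\label{L.2.2}
Let $x$ be a regular point of a solution $u$.

(i) There is $C_0=C_0(H,M,\gamma)\ge1$ such that $u(x,t)\le C_0u(y,t+1)$ whenever $|y-x|\le\de$.

(ii) In the non-local case, $e^{\int_s^t(g(x,u(x,r))-1)dr}u(x,s)\le Ce^{-c(t-s)}u(x,t)$ for $s<t$.

(iii) For each $\eps>0$ there are $R,r>0$, independent of $u$ and $x$, such that $|u(x,t)-u(y,t)|\le\eps$ if $y$ is also regular, $|y-x|\le r$, and $u$ is defined at time $t-R$.
\end{lemma}

\begin{lemma}\label{L.2.3}
There is $\Lambda=\Lambda(M)\ge1$ such that each solution on $\R\times[0,\infty)$ satisfies
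\[
u(x,t+L)\le e^{\Lambda L}u(x,t)^{1-\Lambda L/t}\qquad\text{for }L>0\text{ and }t\ge\max\{1,2\Lambda L\}.
\]
\end{lemma}

By Lemmas \ref{L.2.1} and \ref{L.2.2}(i), there is $L=L(\eps,R)$ such that at any regular point $x$,
\begin{equation}\label{2.6}
u(y,t)\ge\min\{\eps^{-1}u(x,s),1-\eps\}\qquad\text{for }|y-x|\le R\text{ and }t\ge s+L.
\end{equation}
In particular, each entire solution tends locally uniformly to $0$ as $t\to-\infty$ and to $1$ as $t\to\infty$. Considering separately $u\ge e^{-4t}$ and $u<e^{-4t}$ in Lemma \ref{L.2.3} yields
\begin{equation}\label{2.7}
u(x,t+L)\le e^{5\Lambda L}\Big(u(x,t)+e^{-t}\sqrt{u(x,t)}\Big)\qquad\text{for }t\ge\max\{1,4\Lambda L\}.
\end{equation}
For an entire solution $V$ we can send the initial time to $-\infty$, and obtain
\begin{equation}\label{2.8}
V(x,t+L)\le e^{\Lambda L}V(x,t)\qquad\text{for }L\ge0.
\end{equation}

\section{Proof of Theorem \ref{T.1.1} (Asymptotic Ordering of Solutions)}\label{S3}

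Denote the two localized solutions by $\tilde u,\tilde v$. Both tend to $1$ locally uniformly, so we may translate $x$ and assume that their initial data vanish on $[-\de,\infty)$. Then all $x\ge0$ are regular points. The theorem will follow from the next result by sliding.

\begin{proposition}\label{P.3.1}
Let $u(x,t):=\tilde u(x,t+\tau_1)$ and $v(x,t):=\tilde v(x,t+\tau_2)$, with $\tau_1,\tau_2\ge0$. Then at least one of $(u-v)_+$ and $(v-u)_+$ tends to $0$ uniformly on $x\ge0$ as $t\to\infty$.
\end{proposition}

In this section constants may also depend on $u$ and $v$. Let $b$ be as in \eqref{2.2}, and let
\[
\calL:=\partial_t-H-b,\qquad w:=u-v,\qquad S:=u+v.
\]
Then $\calL w=0$, and $\calL S\ge2\gamma uv$ by \eqref{2.3}. Let $h$ solve $\calL h=0$ for $t\ge1$, with $h(\cdot,1)=S(\cdot,1)$. Then $h>0$ and $|w|\le h\le S\le2$.

For $\xi=(x,t)$ and $s\in[1,t]$, let $G^\xi_s$ be the measure on $\R$ such that $q(\xi)=\int q(z,s)dG_s^\xi(z)$ for all bounded solutions of $\calL q=0$. For a function $\phi$ of space and time we write $G_s^\xi[\phi]:=\int\phi(z,s)dG^\xi_s(z)$.

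We first compare $u$ and $v$. By Lemma \ref{L.2.1}, $\tilde v\ge c$ on $[-\de,0]\times[1,\infty)$. As $c\tilde u$ is a sub-solution, comparison on $(0,\infty)$ gives
\begin{equation}\label{3.1}
c\tilde u(x,t)\le\tilde v(x,t+1)\qquad\text{for }x,t\ge0.
\end{equation}
The same holds with $\tilde u,\tilde v$ exchanged. Repeated use of Lemma \ref{L.2.2}(i) now gives $u(x,t)\le Cv(x,t+L)$ for $x,t\ge0$ and some $L>0$. So by \eqref{2.7} and symmetry there is $t_0\ge4\Lambda$ with
\begin{equation}\label{3.2}
u\le C(v+e^{-t})\quad\text{and}\quad v\le C(u+e^{-t})\qquad\text{for }x\ge0,\ t\ge t_0.
\end{equation}

We need three lemmas on $\calL$. The first will control the region far ahead of the front, where $S(x,t+1)$ is much larger than $S(x,t)$.

\begin{lemma}\label{L.3.2}
There is a bounded function $Z\ge S$ on $\R\times[t_0,\infty)$ such that $\calL Z\ge0$, and $Z(x,t)\ge S(x,t+1)$ for $x\ge0$.
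\end{lemma}

\begin{proof}
Let $u^1,v^1,S^1$ be $u,v,S$ evaluated at $(x,t+1)$. Since $b\le g(x,0)$, we have $\calL u^1\ge-M(u^1)^2$. For $x\ge0$, \eqref{2.7} and \eqref{3.2} give
\[
(u^1)^2\le C(u^2+e^{-t}u)\le C(uv+e^{-t}u).
\]
The same applies to $v^1$, so $\calL S^1\ge-C(uv+e^{-t}S)$ for $x\ge0$. Fix a smooth $\chi:\R\to[0,1]$ with
\begin{equation}\label{3.3}
\chi=0\ \text{ on }(-\infty,-\de]\qquad\text{and}\qquad\chi=1\ \text{ on }[0,\infty).
\end{equation}
Then $\calL(\chi S^1)$ equals $\calL S^1$ for $x>\de$ and vanishes for $x<-2\de$. It is bounded on $[-2\de,\de]$, where $uv\ge c$ by Lemma \ref{L.2.1}. Hence $\calL(\chi S^1)\ge-C(uv+e^{-t}S)$ everywhere. Since $\calL((2-e^{-t})S)\ge2\gamma uv+e^{-t}S$, we can take $Z:=\chi S^1+K(2-e^{-t})S$ with a large $K$.
\end{proof}

The second is a Harnack inequality at equal times, with a small error.

\begin{lemma}\label{L.3.3}
For each $\eps>0$ there are $R,B_\eps\ge1$ such that the following holds. If $t\ge R+1$, and $\calL q=0$ and $0\le q\le S$ on $\R\times[t-R,t]$, then for $x\ge0$ and $|y-x|\le\de$,
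\[
q(x,t)\le B_\eps q(y,t)+\eps S(y,t+1).
\]
\end{lemma}

\begin{proof}
Use the upper bound in \eqref{2.4} with $s=t-R$. By \eqref{2.3} and Lemma \ref{L.2.2}(i),(ii) for $u$ and $v$, its first term (if present) is at most $Ce^{-cR}S(y,t+1)$. Fix $R$ with $Ce^{-cR}\le\frac\eps2$. By \eqref{2.1}, there is $B$ such that
\[
e^{2MR}p_R(x-z)\le Bp_R(y-z)+\tfrac\eps2p_{R+1}(y-z)
\]
for all $z$ and $|y-x|\le\de$. So the second term is at most $Be^{2MR}q(y,t)+\frac\eps2S(y,t+1)$.
\end{proof}

The third shows that the region behind the front has little influence on the future.

\begin{lemma}\label{L.3.4}
For each $\eps,\nu>0$ there is $L\ge1$ such that the following holds. If $x\ge0$, $s\ge1$, $\min\{u,v\}(x,s)\ge\nu$, and $s'\ge s+L$, then $h\le\eps S$ on $[x-\de,x+\de]\times[s',\infty)$, and
\[
G^{(y,t)}_{s'}\big[h\one_{(-\infty,x+\de]}\big]\le2\eps\qquad\text{for }y>x+\de\text{ and }t\ge s'.
\]
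\end{lemma}

\begin{proof}
Given $A>\de$, \eqref{2.6} and \eqref{2.3} yield $L_A$ such that $S\ge1$ and $b\le-\frac\gamma2$ on $[x-A,x+A]\times[s+L_A,\infty)$. Choose $\lambda>0$ with $H\cosh(\lambda\,\cdot)\le\frac\gamma2\cosh(\lambda\,\cdot)$. Comparison on this set gives
\[
h(y,t)\le2e^{-\gamma(t-s-L_A)/2}+2\frac{\cosh\lambda(y-x)}{\cosh\lambda A},
\]
and the first claim follows by taking $A$ and then $L$ large. The left side of the second claim solves $\calL q=0$ in $(y,t)$, is at most $h$, and vanishes for $y>x+\de$ at $t=s'$. So it is at most $\eps S$ for $y>x+\de$, by comparison on this half-line.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P.3.1}]
Assume the contrary. Then there are $\nu>0$ and points $\xi_m=(x_m,s_m)$ and $\eta_n=(y_n,t_n)$, with $x_m,y_n\ge0$ and $s_m,t_n\to\infty$, such that $w(\xi_m)\ge\nu$ and $w(\eta_n)\le-\nu$. Thus
\begin{equation}\label{3.4}
w(\xi_m)h(\eta_n)-h(\xi_m)w(\eta_n)\ge2\nu^2.
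\end{equation}
We have $x_m,y_n\to\infty$ because $w\to0$ locally uniformly. By \eqref{3.2}, after decreasing $\nu$ and dropping finitely many points, we also have $\min\{u,v\}\ge\nu$ at all of them.
\smallskip

{\it Step 1: Choice of constants.} The function $w^2/h=\sup_{\lambda\in\R}(2\lambda w-\lambda^2h)$ is a sub-solution for $\calL$. Hence $Q_s(\xi):=G_s^\xi[w^2/h]\in[0,2]$ is non-increasing in $s$. After passing to subsequences, the limits
\[
\alpha_j:=\lim_{m\to\infty}Q_j(\xi_m)\qquad\text{and}\qquad\beta_j:=\lim_{n\to\infty}Q_j(\eta_n)
\]
exist for all integers $j\ge1$. They decrease to some $\alpha_\infty,\beta_\infty$ as $j\to\infty$.

Fix $\eps\in(0,1)$, and let $L$ be from Lemma \ref{L.3.4} for $\eps,\nu$. There is $C_L\ge1$ such that
\begin{equation}\label{3.5}
q(x,s)\le C_Lq(x,s+L)
\end{equation}
for all solutions $q\ge0$ of $\calL q=0$ on $\R\times[s-1,\infty)$. This is the parabolic Harnack inequality in the classical case, and follows from $q_t\ge-(1+2M)q$ in the non-local case. Let $\eps_1:=\eps/C_L$, let $R,B_{\eps_1}$ be from Lemma \ref{L.3.3} for $\eps_1$, and let $\eps_2:=\eps_1/B_{\eps_1}$. Finally, pick an integer $k\ge t_0$ so large that
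\begin{equation}\label{3.6}
\alpha_k-\alpha_\infty\le\eps_2^2\qquad\text{and}\qquad\beta_k-\beta_\infty\le\eps_2^2,
\end{equation}
and so that the conclusions of Lemma \ref{L.3.4} hold for $x=0$ and all $s'\ge k$, with $\eps_1$ in place of $\eps$. Set $l:=k+R$.

For $t\ge k$, the function $N:=Q_k-w^2/h$ is a bounded non-negative super-solution for $\calL$. So is $Y:=3Z+\eps_2^{-2}N$. Let
\[
\Delta(z,z',s):=|w(z,s)h(z',s)-h(z,s)w(z',s)|\le2h(z,s)h(z',s),
\]
and with $\chi$ from \eqref{3.3} define
\[
I(\xi,\eta):=\iint\chi(z-z')\Delta(z,z',l)\,dG^\xi_l(z)\,dG_l^\eta(z').
\]
Since $\chi(r)+\chi(-r)\ge1$, \eqref{3.4} gives for large $m,n$
\begin{equation}\label{3.7}
I(\xi_m,\eta_n)+I(\eta_n,\xi_m)\ge2\nu^2.
\end{equation}

{\it Step 2: Equal times.} We claim that
\begin{equation}\label{3.8}
I((x,t),(y,t))\le C_0\eps_1Z(x,t)Y(y,t)\qquad\text{for }0<x<y-\de\text{ and }t\ge l.
\end{equation}
The left side solves
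\[
q_t=(H_x+H_y)q+[b(x,t)+b(y,t)]q,
\]
and the right side is a super-solution. At $t=l$ the left side vanishes on $\Omega:=\{0<x<y-\de\}$. It is also bounded by
\[
D(x,y,t):=\iint\Delta(z,z',k)\,dG_k^{(x,t)}(z)\,dG_k^{(y,t)}(z')\le2h(x,t)h(y,t),
\]
because $D$ solves the same equation and $D(\cdot,\cdot,l)\ge\Delta(\cdot,\cdot,l)$. So it suffices to bound $D$ by the right side of \eqref{3.8} on the boundary layer of $\Omega$. There either $x\in[-\de,0]$, or $0<x\le y\le x+\de$. In the first case $D\le2\eps_1Z(x,t)Z(y,t)$ by the choice of $k$, which is enough.

In the second case, freeze the measure $G_k^{(y,t)}$ in $D$ and divide by $2h(y,t)$. This gives a solution of $\calL q=0$ between $0$ and $S$, so Lemma \ref{L.3.3} yields
\[
D(x,y,t)\le B_{\eps_1}D(y,y,t)+2\eps_1h(y,t)Z(y,t).
\]
The variance of $(w/h)(\cdot,k)$ with respect to the probability measure $h(y,t)^{-1}h(\cdot,k)dG_k^{(y,t)}$ equals $(N/h)(y,t)$. By the Cauchy-Schwarz inequality, we therefore have at $(y,t)$
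\[
D(y,y,t)\le h\sqrt{2hN}\le h\,(\eps_2h+\eps_2^{-1}N).
\]
Hence $D(x,y,t)\le\eps_1h(y,t)Y(y,t)$. Lemma \ref{L.2.2}(i) gives $h(y,t)\le C_0S(x,t+1)\le C_0Z(x,t)$, and \eqref{3.8} follows.
\smallskip

{\it Step 3: Distant times.} Let $K_0:=\sup Z$. Fix $m$ with $x_m>0$ and $s_m\ge l+1$, and let $s':=s_m+L$. For large $n$,
\[
I(\xi_m,\eta_n)=\int I(\xi_m,(z,s'))\,dG_{s'}^{\eta_n}(z).
\]
The integrand is at most $4h(z,s')$, so by Lemma \ref{L.3.4} the points $z\le x_m+\de$ contribute at most $8\eps$. For $z>x_m+\de$, we use \eqref{3.5} in the first argument and then \eqref{3.8} to get
\[
I(\xi_m,(z,s'))\le C_LI((x_m,s'),(z,s'))\le C_0K_0\eps\,Y(z,s').
\]
We have $G^{\eta_n}_{s'}[Z]\le K_0$ and $G_{s'}^{\eta_n}[N]=Q_k(\eta_n)-Q_{s'}(\eta_n)$. The $\limsup$ of the latter is at most $\beta_k-\beta_\infty\le\eps_2^2$. So with $C_1:=8+C_0K_0(3K_0+1)$, which does not depend on $\eps$,
\begin{equation}\label{3.9}
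\limsup_{n\to\infty}I(\xi_m,\eta_n)\le C_1\eps\qquad\text{for all large }m.
\end{equation}
Exchanging the two sequences gives
\begin{equation}\label{3.10}
\limsup_{m\to\infty}I(\eta_n,\xi_m)\le C_1\eps\qquad\text{for all large }n.
\end{equation}

{\it Step 4: Exchange of limits.} For $\xi=(x,t)$ with $x>\de$ and $t\ge l$, let $\mu^\xi$ be the image of the measure $h(z,l)\one_{z>\de}\,dG_l^\xi(z)$ under the map $z\mapsto(z,(w/h)(z,l))\in[\de,\infty)\times[-1,1]$. Its mass is at most $2$, and the discarded mass on $z\le\de$ is at most $2\eps$ by the choice of $k$. Therefore
\[
\tilde I(\xi,\eta):=\iint\chi(z-z')|\phi-\phi'|\,d\mu^\xi(z,\phi)\,d\mu^\eta(z',\phi')
\]
satisfies $\tilde I\le I\le\tilde I+16\eps$. By Lemma \ref{L.3.2},
\[
\mu^\xi(\{z>A\})\le K_0\sup_{z>A}\frac{S(z,l)}{S(z,l+1)}.
\]
This tends to $0$ as $A\to\infty$. Indeed, for $z\ge0$ the value $\tilde u(z,t)$ lies between $(p_t*\tilde u(\cdot,0))(z)$ and $e^{Mt}$ times that, and likewise for $\tilde v$, so \eqref{2.1} applies.

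The measures $\mu^\xi$ are thus tight, and we can pass to subsequences along which $\mu^{\xi_m}$ and $\mu^{\eta_n}$ converge weakly. Then $\tilde I(\eta_n,\xi_m)$ has a limit as $\min\{m,n\}\to\infty$, and this limit is at most $C_1\eps$ by \eqref{3.10}. Letting $n\to\infty$ and then $m\to\infty$ in \eqref{3.7}, and using \eqref{3.9}, we obtain $2\nu^2\le(2C_1+16)\eps$. This is false for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.1.1}]
Let $A_\pm$ be the set of $\tau\in\R$ for which $(\tilde u(\cdot,t+\tau)-\tilde v(\cdot,t))_\pm$ tends to $0$ uniformly on $x\ge0$. Proposition \ref{P.3.1} gives $A_+\cup A_-=\R$, and both sets are closed because $\tilde u_t$ is bounded for $t\ge1$.

By \eqref{3.1} there is $c\in(0,1)$ with $c\tilde v(x,t)\le\tilde u(x,t+1)$ for $x,t\ge0$. For large $x$, choose $s_x$ with $\tilde u(x,s_x+1)=\frac c4$. Then $s_x\to\infty$ by \eqref{2.5}, and $\tilde v(x,s_x)\le\frac14$. But \eqref{2.6} gives $\tilde u(x,s_x+\tau)\ge\frac12$ for all large $\tau$, uniformly in $x$. So $A_+\neq\R$, and $A_-\ne\R$ by symmetry. Both sets are therefore non-empty, and they intersect because $\R$ is connected. Any $\tau\in A_+\cap A_-$ is as required.

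If $\tau<\tau'$ both work, then $\tilde u(\cdot,t+n(\tau'-\tau))-\tilde u(\cdot,t)\to0$ uniformly on $x\ge0$ for each $n$. For large $n$ this fails at the points $(x,s_x+1)$, so $\tau$ is unique.
\end{proof}

\section{Proof of Theorem \ref{T.1.2}(i),(ii) (Construction of the Critical Solution)}\label{S4}

The following lemma takes the place of the zero number principle.

\begin{lemma}\label{L.4.1}
Let $u$ be a localized solution with $u(\cdot,0)=0$ on $(y_0,\infty)$. Let $\theta\in(0,C_0^{-2}]$ be such that $u\ge\theta$ on $[y_0,y_0+\de]\times[1,\infty)$. Then for each entire solution $V$, $t\ge0$, and $y_0+\de\le x\le y$,
\begin{equation}\label{4.1}
u(x,t+1)<\theta V(x,t)\quad\Longrightarrow\quad u(y,t)\le V(y,t+1).
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
F(x,y,t):=\big(\theta V(x,t)-u(x,t+1)\big)_+\,\big(u(y,t)-V(y,t+1)\big)_+.
\]
Each factor is a sub-solution of $q_t=Hq+2Mq$, so $F_t\le(H_x+H_y)F+4MF$. We have $F=0$ when $x\in[y_0,y_0+\de]$, and when $t=0$ and $y>y_0$. We also have $F=0$ when $y_0+\de\le x\le y\le x+\de$. Otherwise Lemma \ref{L.2.2}(i) would give
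\[
u(y,t)\le C_0u(x,t+1)<C_0\theta V(x,t)\le C_0^2\theta V(y,t+1)<u(y,t).
\]
The comparison principle now gives $F=0$ on $\{y_0+\de<x<y-\de\}$ as well.
\end{proof}

Let $u_n$ be as in Theorem \ref{T.1.2}(ii), for instance with $u_n(\cdot,0)=\one_{(-\infty,-n]}$. Then $t_n:=T_{u_n}(0)\to\infty$ by \eqref{2.5}. By Lemma \ref{L.2.2}(iii) and the boundedness of $\partial_tu_n$ for $t\ge1$, each subsequence of $u_n(x,t+t_n)$ has a further subsequence which converges locally uniformly on $\R^2$ to a continuous solution $U$. We have $U(0,0)=\frac12$, and so $0<U<1$ by \eqref{2.4}.

Lemma \ref{L.2.1} shows that Lemma \ref{L.4.1} applies to all $u_n$ with the same $\theta$. Hence $U$ satisfies \eqref{4.1} for all $t\in\R$, all $x\le y$, and all entire $V$. If $U(x,t)\le\frac12\theta e^{-2\Lambda}V(x,t)$, then $U(x,t+1)<\theta V(x,t-1)$ by \eqref{2.8}. So \eqref{4.1} for $V(\cdot,\cdot-1)$ gives $U(y,t)\le V(y,t)$ for $y\ge x$. Thus {\it every such limit $U$ is critical}.

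The main point is uniqueness, since \eqref{1.2} only compares solutions up to a constant factor.

\begin{lemma}\label{L.4.2}
If $U$ and $V$ are critical, then $U\le V$ on $\R^2$ or $V\le U$ on $\R^2$.
\end{lemma}

\begin{proof}
Let \eqref{1.2} hold for both with the same $\theta$. It then also holds for their time shifts.

We first show that $\inf V/U>0$. Choose $s$ with $U(0,s)<\frac\theta2$, and $L>0$ such that $\tilde V:=V(\cdot,\cdot+L)$ has $\tilde V(0,s)>\frac12$. Assume that $\tilde V(x,t)\le\theta U(x,t)$ for some $x$ and $t\le s$. Then $\tilde V(\cdot,t)\le U(\cdot,t)$ on $[x,\infty)$ because $\tilde V$ is critical. Also $\theta\tilde V(\cdot,t)<U(\cdot,t)$ on $(-\infty,x]$, because $U$ is critical and $U(x,t)>\tilde V(x,t)$. So $\theta\tilde V\le U$ on $\R$ at time $t$, and hence at time $s$, which is false at $(0,s)$. Thus $\tilde V\ge\theta U$ for $t\le s$, and then for all $t$. By \eqref{2.8}, $V\ge\theta e^{-\Lambda L}U$. By symmetry,
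\[
\alpha:=\sup_{\R^2}\Big(1-\frac VU\Big)<1\qquad\text{and}\qquad\beta:=\sup_{\R^2}\Big(1-\frac UV\Big)<1.
\]

Assume that $\alpha,\beta>0$. We will amplify the difference of $U$ and $V$ until it violates \eqref{1.2}. Since fractions of solutions are sub-solutions, $\sup_x(1-V/U)_+$ and $\sup_x(1-U/V)_+$ are non-increasing in $t$. So there are $x_n,y_n$ with
\[
\frac UV(x_n,-n)\to1-\beta\qquad\text{and}\qquad\frac VU(y_n,-n)\to1-\alpha.
\]
After passing to a subsequence and possibly exchanging $U$ and $V$, we may assume that $x_n<y_n$.

Let $\phi:=1-V/U$ and $r:=(\phi_+/\alpha)^\kappa\in[0,1]$, with $\kappa:=3+M\gamma^{-1}(1-\alpha)^{-1}$. Where $\phi>0$ we have
\[
\calM_U\phi=-[g(x,V)-g(x,U)]\frac VU\le-\gamma V\phi\le-\gamma(1-\alpha)U\phi.
\]
Convexity then gives $\calM_Ur\le-MUr$ everywhere. So for $\overline W:=(1-r)U$ we get
\[
\calM_U(1-r)\ge MUr\ge[g(x,\overline W)-g(x,U)](1-r),
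\]
which means that $\overline W$ is a super-solution of \eqref{1.1}. Next, $\underline W:=(1-\beta)(V-U)_+$ is a sub-solution of \eqref{1.1}, because the coefficient $b$ for the pair $U,V$ satisfies $b\le g(x,V)\le g(x,\underline W)$. Where $\underline W>0$ we have $\underline W\le U=\overline W$, so $\underline W\le\overline W$ on $\R^2$.

The solutions with data $\overline W(\cdot,-j)$ at time $-j$ decrease, as $j\to\infty$, to a solution $W$ on $\R^2$ with $\underline W\le W\le\overline W\le U$. It is continuous by Lemma \ref{L.2.2}(iii), and positive because $\underline W(x_n,-n)>0$ for large $n$. So $W$ is an entire solution. For large $n$ we have
\[
U(x_n,-n)\le1-\tfrac\beta2\qquad\text{and}\qquad W(x_n,-n)\ge\tfrac12\beta(1-\beta)U(x_n,-n).
\]
Hence \eqref{2.6} with $\eps:=\frac12\theta\beta(1-\beta)$ yields $L'$, independent of $n$, such that
\[
U(x_n,-n-L')\le\eps U(x_n,-n)\le\theta W(x_n,-n).
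\]
As $U$ is critical, this and \eqref{2.8} give
\[
e^{-\Lambda L'}U(y_n,-n)\le U(y_n,-n-L')\le W(y_n,-n)\le(1-r(y_n,-n))U(y_n,-n).
\]
This contradicts $r(y_n,-n)\to1$. So $\alpha\le0$ or $\beta\le0$.
\end{proof}

By \eqref{2.4}, two ordered entire solutions which agree at one point are identical. So there is only one critical solution with $U(0,0)=\frac12$. For $L>0$, the critical solutions $U$ and $U(\cdot,\cdot+L)$ are ordered as well. Since $U(0,t)\to1$ as $t\to\infty$, the second is strictly larger. This proves (i).

Uniqueness also shows that the whole sequence $u_n(x,t+t_n)$ converges to $U$ locally uniformly. Given $\eps\in(0,\frac12)$ and $R$, \eqref{2.6} yields $L$ such that for $|x|\le R$ and large $n$, both functions are at least $1-\eps$ when $t\ge L$ and at most $\eps$ when $t\le-L$. This proves (ii).

\section{Proofs of Theorem \ref{T.1.2}(iii),(iv) and Corollary \ref{C.1.3} (Speed, Width, and Stationary Media)}\label{S5}

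\begin{proof}[Proof of Theorem \ref{T.1.2}(iii)]
Here constants may depend on $\theta$ from \eqref{1.2}. Shift $U$ and $V$ in time so that $T_U(x)=T_V(x)=0$. By \eqref{2.6} there is a constant $L$ with $U(x,-L)\le\frac\theta2=\theta V(x,0)$, so $U(\cdot,-L)\le V(\cdot,0)$ on $[x,\infty)$. Then \eqref{2.8} and Lemma \ref{L.2.2}(i) give $U(\cdot,2-L)\le CV(\cdot,2)$ there. Lemmas \ref{L.2.2}(i) and \ref{L.2.1} give $V\ge c$ on $[x-\de,x]\times[2,\infty)$. After decreasing $c$, comparison yields $cU(\cdot,t-L)\le V(\cdot,t)$ on $[x,\infty)$ for $t\ge2$. With $t:=T_U(y)_++L+2$ we get $V(y,t)\ge\frac c2$, and so $T_V(y)\le t+C$ by \eqref{2.6}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.1.2}(iv)]
Let $V$ be a transition front and let $u,y_0,\theta$ be as in Lemma \ref{L.4.1}. We claim that for each $\eps\in(0,\frac12)$ there is $\ell$, depending on $u$ only through $\theta$, such that
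\begin{equation}\label{5.1}
t\ge\ell\ \text{ and }\ u(y,t)\ge\eps\quad\Longrightarrow\quad u(x,t)>1-\eps\ \text{ for }y_0+\de\le x\le y-\ell.
\end{equation}
By \eqref{2.6} there is $L$ such that $u(x,s+1)\ge\frac12\theta e^{-\Lambda}$ implies $u(x,s+L)>1-\eps$ when $x\ge y_0+\de$. Let $s:=t-L$. If $t$ is large and $u(y,t)\ge\eps$, then Lemma \ref{L.2.3} gives $u(y,s)>\eps':=\frac12\eps^2e^{-2\Lambda L}$. Shift $V$ in time so that $V(y,s+1)=\eps'$. Since $V$ has bounded width, $V(x,s+1)\ge\frac12$ for $x\le y-\ell$ if $\ell$ is large. For such $x\ge y_0+\de$, \eqref{4.1} and \eqref{2.8} give
\[
u(x,s+1)\ge\theta V(x,s)\ge\tfrac12\theta e^{-\Lambda},
\]
and \eqref{5.1} follows.

As $u\to1$ locally uniformly, this bounds the width of $u$. Applying \eqref{5.1} to the $u_n$ from (ii) and passing to the limit, we find that $U(y,t)>\eps$ implies $U(\cdot,t)\ge1-\eps$ on $(-\infty,y-\ell]$. This holds for each $\eps\in(0,\frac12)$, and $0<U<1$. So $U$ has the required limits at $\pm\infty$ and bounded width.
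\end{proof}

\begin{proof}[Proof of Corollary \ref{C.1.3}]
Let $u^y$ be the solution with initial datum $\one_{(-\infty,y]}$. Fix $R\ge1$, and for integers $n>\de$ let
\[
E_n(f):=\sup_{|x|\le R,\ t\ge0}|u^{-n}(x,t)-U(x,t-T_{u^{-n}}(0))|+|T_{u^{-n}}(1)-T_{u^{-n}}(0)-T_U(1)|.
\]
These quantities are uniformly bounded by \eqref{2.6}. By Theorem \ref{T.1.2}(i),(ii) they are measurable in $f$ and tend to $0$ for every $f$. The normalized critical solution for $f_n:=f(\cdot+n,\cdot)$ is $U(x+n,t+T_U(n))$. So if we let
\[
\sigma_n:=T_{u^0}(n)-T_U(n)\qquad\text{and}\qquad d_n:=\sup_{|x-n|\le R,\ t\ge0}|u^0(x,t)-U(x,t-\sigma_n)|,
\]
then $d_n+|\sigma_{n+1}-\sigma_n|=E_n(f_n)$.

(i) As in Breiman \cite{Breiman}, apply the ergodic theorem to $\sup_{n\ge m}E_n$ and then let $m\to\infty$. This shows that the Ces\`aro averages of $E_n(f_n)$ tend to $0$ almost surely. Hence so do those of $d_n$, and $\sigma_n=o(n)$. The increments $T_U(n+1)-T_U(n)$ form a bounded ergodic sequence, so $T_U(n)/n$ has a deterministic limit. This is also the limit of $T_{u^0}(n)/n$, which is positive by \eqref{2.5}, and we call it $1/c_*$. We have proved the claim for $u^0$, with $\tau=0$. It extends to all localized solutions by Theorem \ref{T.1.1}, with \eqref{2.5} covering bounded times.

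(ii) Now $f_n=f$, so $d_n\to0$ and $\sigma_{n+1}-\sigma_n\to0$. Uniqueness gives $U(x+1,t+1/c_*)=U(x,t)$. Since $U(\cdot,t)$ tends to $0$ and $1$ uniformly on $[0,1]$ as $t\to-\infty$ and $t\to\infty$, it is a transition front. We also have $T_{u^0}(n+1)-T_{u^0}(n)\to1/c_*$. For large $n$, let $\sigma(t):=\sigma_n$ on $[T_{u^0}(n),T_{u^0}(n+1))$. For such $t$, the front $U(\cdot,t-\sigma(t))$ is located at a bounded distance from $n$, and it is within $d_n$ of $u^0(\cdot,t)$ on $[n-R,n+R]$. Since $R$ is arbitrary, \eqref{5.1} makes the convergence uniform on $x\ge0$. Theorem \ref{T.1.1} and $\sigma(t+\tau)-\sigma(t)\to0$ extend it to all localized solutions.
\end{proof}

\section{Proof of Lemma \ref{L.2.2} (Forward Harnack Inequality)}\label{S6}

In the classical case, (iii) is parabolic regularity. For (i), extend $u$ by $0$ to negative times on $(x-1,x+1)$ if needed. The parabolic Harnack inequality gives $u(x,t)\le Cu(y,t+\frac12)$ for $|y-x|\le\frac12$, and it remains to apply $P_{1/2}$. So let $H$ be non-local, and let $a(x):=g(x,0)$.

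(i) The value $u(x,t)$ can grow on its own at the rate $a(x)-1$. We show that the nearby values grow strictly faster. Choose $\rho>0$ with $J\ge\frac12J(0)$ on $[-2\rho,2\rho]$, and let
\[
\psi(y):=\frac{2\kappa}{2\kappa+M|y|}\one_{[-\rho,\rho]}(y).
\]
Since $\kappa^{-1}\int\psi\to\infty$ as $\kappa\to0$, we can fix $\kappa\in(0,M)$ so that $J*\psi\ge(2\kappa+M|y|)\psi$ on $\R$. Let $\mu(x):=a(x)-1+\kappa$. For $u\le\kappa/M$ we have $g(y,u)\ge a(x)-M|y-x|-\kappa$. Hence for any $\sigma\ge0$, the function
\[
(y,t)\mapsto\min\{\sigma e^{\mu(x)t},\kappa/M\}\,\psi(y-x)
\]
is a sub-solution for $t\ge0$, provided $\sigma\le\kappa/M$.

Let $j(s):=(J*u)(x,s)\le1$. Positivity of $p_{1/2}$ gives $u(\cdot,s+\frac12)\ge cj(s)\psi(\cdot-x)$, with $c\le\kappa/M$. Using the sub-solution for the time $t-s$ and then $p_{1/2}$ again, we find a constant $c_1>0$ such that
\begin{equation}\label{6.1}
u(y,t+1)\ge c_1\min\{j(s)e^{\mu(x)(t-s)},1\}\qquad\text{for }|y-x|\le\de\text{ and }s\le t.
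\end{equation}
If $u(y,t+1)\ge c_1$, then (i) holds for any $C_0\ge c_1^{-1}$. Otherwise \eqref{6.1} gives $j(s)\le c_1^{-1}e^{-\mu(x)(t-s)}u(y,t+1)$ for all $s\le t$. Integrating $u_t\le j+(a(x)-1)u$ at $x$ then yields
\begin{equation}\label{6.2}
u(x,t)\le e^{(a(x)-1)(t-s)}u(x,s)+(c_1\kappa)^{-1}u(y,t+1).
\end{equation}
This proves (i) when $u(x,0)=0$. It also proves it for a solution on $\R^2$ if
\begin{equation}\label{6.3}
\liminf_{s\to-\infty}e^{(1-a(x))s}u(x,s)=0.
\end{equation}

It remains to prove \eqref{6.3} when $u$ is an entire solution, since smaller solutions inherit it. As $u<1$, Lemma \ref{L.2.1} shows that the average of $u(\cdot,t)$ over $[x-\de,x+\de]$ tends to $0$ as $t\to-\infty$. So $u(y,t+1)<c_1$ for some $t$ and some $|y-x|\le\de$. By \eqref{6.1}, for each $x$,
\begin{equation}\label{6.4}
(J*u)(x,s)=O(e^{\mu(x)s})\qquad\text{as }s\to-\infty.
\end{equation}
Take an interval around $x$ on which $|y-x|\le\rho$ and $a(y)\le a(x)+\frac\kappa2$. The integral of $e^{(1-a(y))s}u(y,s)$ over it is $O(e^{\kappa s/2})$. By Fatou's lemma, \eqref{6.3} holds for almost all $x$. So (i) holds for almost all $x$, and then for all $x$ by continuity. In particular, $u(x,s)\le C_0(J*u)(x,s+1)$, and \eqref{6.4} now gives \eqref{6.3} for every $x$.

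(ii) We may assume that $u(x,s)>0$. Let $k:=j/u(x,\cdot)\ge0$, so that $\partial_t\log u=k+g-1$ at $x$. The left side of (ii) then equals $u(x,t)\exp(-\int_s^tk)$. If $\int_r^{r+2}k\le1$, then (i) gives for $r'\in[r+1,r+2]$
\[
u(x,r')\le e^{1+M}u(x,r'-1)\le C_0e^{1+M}j(r').
\]
So in any case $\int_r^{r+2}k\ge C_0^{-1}e^{-1-M}$ for all $r\ge s$, and (ii) follows.

(iii) The function $d:=u(x,\cdot)-u(y,\cdot)$ satisfies
\[
|d'-(\beta-1)d|\le\omega:=\|J(\cdot+x-y)-J\|_{L^1}+M|x-y|,
\]
where $\beta(t)$ is the difference quotient of $f(x,\cdot)$ between $u(x,t)$ and $u(y,t)$. As in \eqref{2.3}, $\beta$ is at most $g(x,u(x,t))$, and at most $g(y,u(y,t))+M|x-y|$. Since $|d|\le u(x,\cdot)+u(y,\cdot)$, using (ii) at $x$ and $y$ gives
\[
|d(t)|\le2Ce^{(M|x-y|-c)R}+Re^{MR}\omega.
\]
It remains to take $R$ large and then $|x-y|$ small.

\section{Proof of Lemma \ref{L.2.3} (Backward Harnack Inequality)}\label{S7}

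The argument is in the spirit of Hamilton's estimates for the heat equation \cite{Hamilton}. By approximation, we may assume that $\inf u(\cdot,0)>0$. In the classical case we may also assume that $u(\cdot,0)$ and $g$ are smooth with bounded derivatives. (Extend $g$ by $g(x,0)$ to $u<0$ and by odd reflection to $u>1$, and mollify with an even kernel. This preserves (F1) and $g_u\le0$, which is all we use.) All the functions below are then bounded on bounded time intervals.

Let $\calM:=\calM_u$, $\phi:=-\log u\ge0$, and $E:=u_t/u$. Since $f$ does not depend on $t$, we have $\calM E=ug_uE$, and so $\calM E_+\le0$ in the weak sense. Let $z:=u_x/u$ in the classical case and $z:=0$ in the non-local case. With $\beta(t):=\min\{t,1\}$ and $\alpha(t):=\int_0^t\beta$, define
\[
F:=\alpha E_++\beta z^2-3\phi-Kt.
\]
We claim that $\calM F\le0$ if $K=K(M)$ is large.

In the non-local case let $r:=(J*u)/u$, so that $E\le r+M$. By Jensen's inequality,
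\[
\calM\phi=-E+\int_\R J(x-y)\frac{u(y,t)}{u(x,t)}\log\frac{u(y,t)}{u(x,t)}dy\ge-E+r\log r.
\]
Hence $\calM F\le4(r+M)-3r\log r-K\le0$.

In the classical case $E=z_x+z^2+g$, $\calM\phi=z^2-g$, and $\calM z=g_x+ug_uz$. The last identity gives $\calM z^2\le2M|z|-2z_x^2$. Hence
\[
\calM F\le\beta\big(|z_x|+z^2+M+2M|z|-2z_x^2\big)+z^2-3(z^2-M)-K\le\tfrac18+M^2+4M-K\le0.
\]

As $F(\cdot,0)\le0$, the maximum principle gives $F\le0$. For $t\ge1$ we have $\alpha\ge\frac t2$, so
\[
-\phi_t=E\le\Lambda\Big(1+\frac\phi t\Big),\qquad\text{with }\Lambda:=\max\{6,2K\}.
\]
Thus $(t^\Lambda\phi)_t\ge-\Lambda t^\Lambda$, and integration yields
\[
\phi(x,t+L)\ge\Big(\frac t{t+L}\Big)^\Lambda\phi(x,t)-\Lambda L\ge\Big(1-\frac{\Lambda L}t\Big)\phi(x,t)-\Lambda L.
\]
This is the claim of the lemma.

\begin{thebibliography}{99}

\bibitem{Aidekon} E. A\"id\'ekon, {\it Convergence in law of the minimum of a branching random walk}, Ann. Probab. {\bf 41} (2013).

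\bibitem{Angenent} S. Angenent, {\it The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. {\bf 390} (1988).

\bibitem{BH} H. Berestycki and F. Hamel, {\it Generalized transition waves and their properties}, Comm. Pure Appl. Math. {\bf 65} (2012).

\bibitem{Bramson} M. Bramson, {\it Convergence of solutions of the Kolmogorov equation to travelling waves}, Mem. Amer. Math. Soc. {\bf 44} (1983).

\bibitem{Breiman} L. Breiman, {\it The individual ergodic theorem of information theory}, Ann. Math. Statist. {\bf 28} (1957).

\bibitem{CDO} J. \v Cern\'y, A. Drewitz, and P. Oswald, {\it On the tightness of the maximum of branching Brownian motion in random environment}, arXiv:2212.12390.

\bibitem{CDS} J. \v Cern\'y, A. Drewitz, and L. Schmitz, {\it (Un-)bounded transition fronts for the parabolic Anderson model and the randomized F-KPP equation}, arXiv:2102.01049.

\bibitem{CDM} J. Coville, J. D\'avila, and S. Mart\'inez, {\it Pulsating fronts for nonlocal dispersion and KPP nonlinearity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 30} (2013).

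\bibitem{DHH} A. Drewitz, P. Hanigk, and L. Hartung, {\it Sublinear power-law growth of level set diameters in heterogeneous F-KPP equations}, arXiv:2611.03332.

\bibitem{DS} A. Drewitz and L. Schmitz, {\it Invariance principles and log-distance of F-KPP fronts in a random medium}, Arch. Ration. Mech. Anal. {\bf 246} (2022).

\bibitem{DGM} A. Ducrot, T. Giletti, and H. Matano, {\it Existence and convergence to a propagating terrace in one-dimensional reaction-diffusion equations}, Trans. Amer. Math. Soc. {\bf 366} (2014).

\bibitem{Fisher} R. Fisher, {\it The wave of advance of advantageous genes}, Ann. Eugenics {\bf 7} (1937).

\bibitem{GF} J. G\"artner and M. Freidlin, {\it The propagation of concentration waves in periodic and random media}, Dokl. Akad. Nauk SSSR {\bf 249} (1979).

\bibitem{Giletti} T. Giletti, {\it Convergence to pulsating traveling waves with minimal speed in some KPP heterogeneous problems}, Calc. Var. Partial Differential Equations {\bf 51} (2014).

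\bibitem{Graham} C. Graham, {\it The Bramson correction for integro-differential Fisher-KPP equations}, Commun. Math. Sci. {\bf 20} (2022).

\bibitem{HN} F. Hamel and G. Nadin, {\it Diameters of the level sets for reaction-diffusion equations in nonperiodic slowly varying media}, Proc. Amer. Math. Soc. {\bf 150} (2022).

\bibitem{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre, and L. Ryzhik, {\it The logarithmic delay of KPP fronts in a periodic medium}, J. Eur. Math. Soc. {\bf 18} (2016).

\bibitem{Hamilton} R. Hamilton, {\it A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. {\bf 1} (1993).

\bibitem{KPP} A. Kolmogorov, I. Petrovskii, and N. Piskunov, {\it \'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique}, Bull. Univ. \'Etat Moscou S\'er. A {\bf 1} (1937).

\bibitem{LXZZ} X. Liang, L. Xu, Q. Zhou, and T. Zhou, {\it An upper bound for the mean speed of transition fronts and unbounded front widths for Fisher-KPP equations in almost periodic media}, arXiv:2609.30760.

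\bibitem{LZ} T. S. Lim and A. Zlato\v s, {\it Transition fronts for inhomogeneous Fisher-KPP reactions and non-local diffusion}, Trans. Amer. Math. Soc. {\bf 368} (2016); arXiv:1403.0166.

\bibitem{MNRR} A. Mellet, J. Nolen, J.-M. Roquejoffre, and L. Ryzhik, {\it Stability of generalized transition fronts}, Comm. Partial Differential Equations {\bf 34} (2009).

\bibitem{Nadin} G. Nadin, {\it Critical travelling waves for general heterogeneous one-dimensional reaction-diffusion equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 32} (2015).

\bibitem{NR} G. Nadin and L. Rossi, {\it Generalized transition fronts for one-dimensional almost periodic Fisher-KPP equations}, Arch. Ration. Mech. Anal. {\bf 223} (2017).

\bibitem{NRRZ} J. Nolen, J.-M. Roquejoffre, L. Ryzhik, and A. Zlato\v s, {\it Existence and non-existence of Fisher-KPP transition fronts}, Arch. Ration. Mech. Anal. {\bf 203} (2012).

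\bibitem{Roq} J.-M. Roquejoffre, {\it The Dynamics of Front Propagation in Nonlocal Reaction-Diffusion Equations}, Springer, 2024.

\bibitem{Shen} W. Shen, {\it Traveling waves in diffusive random media}, J. Dynam. Differential Equations {\bf 16} (2004).

\bibitem{Uchi} K. Uchiyama, {\it The behavior of solutions of some non-linear diffusion equations for large time}, J. Math. Kyoto Univ. {\bf 18} (1978).

\bibitem{ZlaInhomog} A. Zlato\v s, {\it Transition fronts in inhomogeneous Fisher-KPP reaction-diffusion equations}, J. Math. Pures Appl. {\bf 98} (2012).

\bibitem{ZlaGen} A. Zlato\v s, {\it Generalized traveling waves in disordered media: existence, uniqueness, and stability}, Arch. Ration. Mech. Anal. {\bf 208} (2013).

\end{thebibliography}

\end{document}
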